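\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{maintheorem*}{Main Theorem}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\numberwithin{equation}{section}

\newcommand{\mumu}{\boldsymbol{\mu}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\kbar}{\overline{\Bbbk}}

\title{Solid projective spaces with infinite pliability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p\geqslant 7$, we construct uncountably many pairwise non-isomorphic $G$-Mori fibre spaces that are $G$-birational to $\PP^{p-1}$, where $G\cong\mumu_p^2$ is the Heisenberg group, although $\PP^{p-1}$ is $G$-solid. For every prime $p$ and every finite subgroup $G\subset\mathrm{PGL}_p(\CC)$ containing the Heisenberg group, we prove that all $G$-Mori fibre spaces $G$-birational to $\PP^{p-1}$ are K-polystable Fano varieties, that their canonical classes generate subgroups of index $p$ in their invariant class groups, and that the only smooth one is $\PP^{p-1}$. We obtain parallel results for Severi--Brauer varieties of prime degree.
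\end{abstract}

\maketitle

\tableofcontents

All fields have characteristic zero. Varieties are projective and geometrically irreducible.

\section{Introduction}
\label{section:intro}

Let $G$ be a finite subgroup in $\mathrm{PGL}_{n+1}(\CC)$. Its conjugacy class in the Cremona group is studied through the $G$-Mori fibre spaces that are $G$-birational to $\PP^n$. If the base of each of them is a point, $\PP^n$ is called \emph{$G$-solid} \cite{AO}. These spaces are then Fano varieties with terminal singularities, and the set $\mathcal{P}_G(\PP^n)$ of their isomorphism classes is the \emph{$G$-pliability} of $\PP^n$, cf.~\cite{CM}.

In low dimensions, a solid action has very few models. If $\PP^2$ is $G$-solid, it is its own only model \cite{Sakovics}. Building on \cite{CSh19,CDK}, Cheltsov and Sarikyan \cite{CSa} listed the groups $G$ for which $\PP^3$ is $G$-solid. For these groups, the outcome is as follows:
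\begin{itemize}
\item if $G$ is primitive, then $\mathcal{P}_G(\PP^3)=\{\PP^3\}$, that is, $\PP^3$ is $G$-birationally rigid;
\item if $G$ is imprimitive, then $\mathcal{P}_G(\PP^3)=\{\PP^3,X_{24}\}$ for one toric threefold $X_{24}$.
\end{itemize}
For $n\geqslant 3$, Cheltsov, Mangolte and Shramov \cite{CMS} used toric models to show that $\PP^n$ can be $G$-birationally rigid only when $G$ is primitive, and they found rigid actions on $\PP^4$, $\PP^5$ and $\PP^7$.

Two questions arise. Is the pliability of a solid linear action always finite? Can one control \emph{all} of its members in high dimensions, where the invariant subvarieties of small degree cannot be listed? We show that the first question has a negative answer, and we give a positive answer to the second for a natural class of groups.

Fix a prime $p$, and let $\HH_p\cong\mumu_p^2$ be the subgroup in $\mathrm{PGL}_p(\CC)$ generated by
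$$
x_a\mapsto x_{a+1}\quad\text{and}\quad x_a\mapsto e^{\frac{2\pi\sqrt{-1}a}{p}}x_a,
$$
where the indices are taken modulo $p$. We call it the \emph{Heisenberg group}.

\begin{example}
\label{example:models}
Let $p=2g+1\geqslant 7$, and let $C\subset\PP^{p-1}$ be an \emph{elliptic normal curve}, that is, a smooth curve of genus one embedded by a complete linear system of degree~$p$. Every elliptic curve has such an embedding in which its translations of order $p$ are induced by $\HH_p$, see \cite{Hulek}. Let $S_j$ be the closure of the union of the linear spans of $j$ points of~$C$. For $2\leqslant j\leqslant g-1$ and a sufficiently divisible $N>0$, consider all hypersurfaces of degree $gN$ that have multiplicity at least $(g-j)N$ along $S_j$. We denote by $Y_{C,j}$ the image of the rational map given by this linear system.
\end{example}

\begin{maintheorem*}
Let $p$ be a prime, and let $G$ be a finite subgroup in $\mathrm{PGL}_p(\CC)$ that contains $\HH_p$. Then $\PP^{p-1}$ is $G$-solid, and the following assertions hold.
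\begin{enumerate}[\normalfont(i)]
\item Every $Y\in\mathcal{P}_G(\PP^{p-1})$ is K-polystable, satisfies $\alpha_G(Y)\geqslant 1$, and has
$$
\Cl^G(Y)/\ZZ K_Y\cong\ZZ/p\ZZ.
$$
\item If $Y\in\mathcal{P}_G(\PP^{p-1})$ is smooth, or just locally factorial, then $Y\cong\PP^{p-1}$.
\item If $p\geqslant 7$ and $C$ is a $G$-invariant elliptic normal curve, then $Y_{C,j}\in\mathcal{P}_G(\PP^{p-1})$ for all $2\leqslant j\leqslant\frac{p-3}{2}$. One has $\Cl(Y_{C,j})\cong\ZZ$. The abstract variety $Y_{C,j}$ determines the number $j$ and the isomorphism class of the curve $C$.
\end{enumerate}
\end{maintheorem*}

\begin{corollary}
\label{corollary:uncountable}
For every prime $p\geqslant 7$, the space $\PP^{p-1}$ is $\HH_p$-solid and its $\HH_p$-pliability is uncountable.
\end{corollary}

The implication ``primitive and solid $\Rightarrow$ rigid'' also fails in higher dimensions. This contributes to \cite[Question~1.3]{CMS}, which asks for which groups $\PP^n$ is rigid.

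\begin{corollary}
\label{corollary:primitive}
Let $p\geqslant 7$ be a prime such that $p\not\equiv 1\bmod 12$. Then there is a primitive finite subgroup $G\subset\mathrm{PGL}_p(\CC)$ for which $\PP^{p-1}$ is $G$-solid but not $G$-birationally rigid.
\end{corollary}

The proofs also work with a Galois group in place of $G$. Recall that a Severi--Brauer variety of degree $p$ over a field $\Bbbk$ is a $\Bbbk$-form of $\PP^{p-1}$.

\begin{theorem}
\label{theorem:SB}
Let $X$ be a non-trivial Severi--Brauer variety of prime degree $p$ over a field $\Bbbk$. Then $X$ is solid, and its pliability $\mathcal{P}(X)$ has the following properties.
\begin{enumerate}[\normalfont(i)]
\item If $Y\in\mathcal{P}(X)$, then $Y_{\kbar}$ is K-polystable and $\Cl(Y)=\ZZ K_Y$.
\item Every smooth $Y\in\mathcal{P}(X)$ is a Severi--Brauer variety.
\item If $p\geqslant 7$ and $X$ contains a curve that becomes an elliptic normal curve $C$ over~$\kbar$, then $\mathcal{P}(X)$ contains a form of $Y_{C,j}$ for all $2\leqslant j\leqslant\frac{p-3}{2}$.
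\item If $\Bbbk$ is Hilbertian, for instance a number field, then $\mathcal{P}(X)$ is finite if and only if $p\leqslant 3$.
\end{enumerate}
\end{theorem}

If $\Bbbk\supset\CC$ and $X$ corresponds to a cyclic algebra, then $X$ is a twist of $\PP^{p-1}$ by an $\HH_p$-torsor, so (iii) applies to every complex elliptic curve. For genus one curves in Severi--Brauer varieties over number fields, see \cite{AAS}. Solid surfaces with infinite pliability over non-closed fields were found by Kurz and Yasinsky \cite{KY}. They are del Pezzo surfaces of degree six, which have no geometric moduli. In contrast, the varieties $Y_{C,j}$ remain distinct over an algebraically closed field, even after the group action is forgotten.

We do not use the Noether--Fano inequality. The starting point is a known divisibility of Euler characteristics in dimensions below $p-1$, see \cite{ELW,Haution}, and \cite[Example~20]{KollarELW} for Severi--Brauer varieties. Solidity is a quick consequence of it. Cheltsov and Shramov \cite{CSh14} used a congruence of this kind to prove that $\alpha_{\HH_p}(\PP^{p-1})\geqslant 1$. We apply it on all birational models, where it becomes a non-vanishing theorem for Weil divisors. This yields assertions (i) and (ii) of Main Theorem. It also shows that every orbit of exceptional log canonical places of an invariant anticanonical divisor produces a Fano model, and $Y_{C,j}$ arises in this way.

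To see that $Y_{C,j}$ is terminal, we compare it with the two projective spaces joined by the Pfaffian Cremona transformation of the curve $C$. This transformation is known \cite{Polishchuk,Fisher}, and its description by extensions of line bundles goes back to Bertram \cite{Bertram}. The models used for Theorem~\ref{theorem:SB}(iv) are forms of toric varieties, in the spirit of \cite{CDK,CMS}.

\begin{remark}
We do not list all members of $\mathcal{P}_G(\PP^{p-1})$. We do not know whether $\mathcal{P}_{\HH_5}(\PP^4)$ is finite, nor whether $\PP^{p-1}$ is birationally rigid with respect to the full normalizer of $\HH_p$ for large $p$. By Main Theorem, the latter question is about the existence of singular models.
\end{remark}

The paper is organized as follows. Section~\ref{section:Euler} contains the congruences and the non-vanishing theorem. In Section~\ref{section:Fano}, we compute the class groups of Fano models and construct models from log canonical places. Section~\ref{section:secant} is devoted to secant varieties of elliptic normal curves. The results stated above are proved in Section~\ref{section:proof}.

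\section{Euler characteristics modulo $p$}
\label{section:Euler}

We treat two situations simultaneously:
\begin{enumerate}[(a)]
\item $\Bbbk=\CC$, the group $G$ is finite, and $\Gamma=G$;
\item $\Bbbk$ is any field, the group $G$ is trivial, and $\Gamma=\mathrm{Gal}(\kbar/\Bbbk)$.
\end{enumerate}
If $Y$ is a variety over $\Bbbk$ with an action of $G$, then $\Gamma$ acts on $\overline{Y}=Y_{\kbar}$. Points, divisors and valuations are taken on $\overline{Y}$, and the words \emph{orbit} and \emph{invariant} refer to $\Gamma$. For a normal $Y$, we write $\Cl^\Gamma(Y)=\Cl(\overline{Y})^\Gamma$. Resolutions and the Minimal Model Program \cite{BCHM} are used in their equivariant form over $\Bbbk$, see \cite{Prokhorov}. A $G$-Mori fibre space over a point is a terminal Fano variety $Y$ with $\mathrm{rk}\,\Cl^\Gamma(Y)=1$.

Fix a prime $p$ and a smooth geometrically rationally connected variety $X$ of dimension $p-1$ with an action of $G$. We assume that
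\begin{equation}
\label{equation:assumption}
\text{the length of every orbit in $X(\kbar)$ is divisible by $p$.}
\end{equation}
In case (a), this holds for $X=\PP^{p-1}$ and $G\supset\HH_p$, since the $p$-group $\HH_p$ has no fixed points. In case (b), it holds for a non-trivial Severi--Brauer variety of degree $p$, since $p$ divides the degree of every splitting field.

By a \emph{model} we mean a normal variety with an action of $G$ that is $G$-birational to $X$. Canonical divisors on models are chosen to be invariant. To do this, take a rational volume form defined over $\Bbbk$ on $X/G$ and pull it back.

We need the following result. Case (b) is in \cite[\S1]{ELW}, see also \cite{KollarELW}. Case (a) is the fixed point theorem of \cite[\S1.2]{Haution}, applied to a Sylow $p$-subgroup of $G$.

\begin{theorem}
\label{theorem:divisibility}
Let $V$ be a projective $\Bbbk$-scheme of dimension at most $p-2$ with an action of $G$. If the length of every orbit in $V(\kbar)$ is divisible by $p$, then $p$ divides $\chi(V,\mathcal{F})$ for every $G$-equivariant coherent sheaf $\mathcal{F}$ on $V$.
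\end{theorem}

\begin{corollary}
\label{corollary:chi}
Let $W$ be a smooth model with a birational $G$-morphism $W\to X$.
\begin{enumerate}[\normalfont(1)]
\item If $\mathcal{F}$ is a $G$-equivariant coherent torsion sheaf on $W$, then $\chi(\mathcal{F})\equiv 0\bmod p$.
\item If $D$ is an invariant divisor on $W$, then $\chi(\OO_W(D))\equiv 1\bmod p$.
\end{enumerate}
\end{corollary}

\begin{proof}
The variety $W$ inherits \eqref{equation:assumption}, so (1) is Theorem~\ref{theorem:divisibility} for the support of $\mathcal{F}$. For (2), write $D=D_+-D_-$ with $D_{\pm}$ effective and invariant. Applying (1) to $\OO_W(D_+)/\OO_W(D)$ and to $\OO_W(D_+)/\OO_W$, we get $\chi(\OO_W(D))\equiv\chi(\OO_W)=1$.
\end{proof}

\begin{proposition}
\label{proposition:solid}
There is no dominant $G$-equivariant rational map $X\dashrightarrow S$ with rationally connected general fibre such that $0<\dim S<p-1$. In particular, every $G$-Mori fibre space that is $G$-birational to $X$ has a point as its base.
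\end{proposition}

\begin{proof}
Suppose that such a map exists. We may assume that $S$ is smooth, and resolve the map to a morphism $\eta\colon W\to S$ with $W$ as in Corollary~\ref{corollary:chi}. The structure sheaf of a general fibre has no higher cohomology, so $R\eta_*\OO_W=\OO_S$ by \cite[Theorem~7.1]{Kollar86}. Hence $\chi(\OO_S)=1$. By Theorem~\ref{theorem:divisibility}, there is an orbit $\Sigma\subset S(\kbar)$ whose length is prime to $p$. The projection formula gives
$$
\sum_{i\geqslant 0}(-1)^i\chi\big(W,L_i\eta^*\OO_\Sigma\big)=\chi\big(S,\OO_\Sigma\big)=|\Sigma|.
$$
The sum is finite because $S$ is smooth. The sheaves $L_i\eta^*\OO_\Sigma$ are equivariant, and they are torsion sheaves because $\dim S>0$. This contradicts Corollary~\ref{corollary:chi}(1).

The last assertion follows, since varieties of Fano type are rationally connected \cite{Zhang}.
\end{proof}

The next lemma is the non-vanishing theorem mentioned in the introduction.

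\begin{lemma}
\label{lemma:non-vanishing}
Let $Y$ be a model with klt singularities, and let $D$ be an invariant $\QQ$-Cartier Weil divisor on $Y$ such that $D-K_Y$ is nef and big. Then $h^0(\OO_Y(D))\equiv 1\bmod p$. In particular, $|D|\ne\varnothing$.
\end{lemma}

\begin{proof}
Let $\pi\colon W\to Y$ be a log resolution of $(Y,D-K_Y)$ that dominates $X$, and set
$$
D_W=K_W+\big\lceil\pi^*(D-K_Y)\big\rceil.
$$
By Kawamata--Viehweg vanishing and Corollary~\ref{corollary:chi}, we have $h^0(\OO_W(D_W))\equiv 1\bmod p$. Now $\pi_*D_W=D$, and $D_W\geqslant\lfloor\pi^*D\rfloor$ because all discrepancies of $Y$ exceed $-1$. Therefore $D_W$ and $D$ have the same sections.
\end{proof}

\begin{lemma}
\label{lemma:alpha}
Let $Y$ be a model that is a Fano variety with klt singularities. Then $(Y,\Delta)$ is log canonical for every invariant effective $\QQ$-divisor $\Delta\sim_{\QQ}-K_Y$. Consequently, $\alpha_G(Y)\geqslant 1$ and $\overline{Y}$ is K-polystable.
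\end{lemma}

\begin{proof}
Suppose that $(Y,\Delta)$ is not log canonical. Then $(Y,\lambda\Delta)$ is not klt for some positive rational $\lambda<1$. Take a log resolution $\pi\colon W\to Y$ of this pair that dominates $X$, and set
$$
D_W=K_W+\big\lceil-\pi^*(K_Y+\lambda\Delta)\big\rceil.
$$
As in the previous proof, $D_W$ has a non-zero section. This section is a constant function, since $\pi_*D_W=-\lfloor\lambda\Delta\rfloor\leqslant 0$. Hence $D_W\geqslant 0$, which says that $(Y,\lambda\Delta)$ is klt. This is a contradiction.

If $\mathcal{M}\subset|-mK_Y|$ is an invariant linear system, we apply this to the average of the conjugates of one of its members, divided by $m$. It follows that $(Y,\frac{1}{m}\mathcal{M})$ is log canonical, so $\alpha_G(Y)\geqslant 1$. By \cite[Corollary~1.3]{Zhuang}, the inequality $\alpha_G(Y)>\frac{p-1}{p}$ implies that $\overline{Y}$ is K-polystable.
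\end{proof}

\section{Equivariant geometry of projective space: Fano models}
\label{section:Fano}

We keep the setting of Section~\ref{section:Euler}, and from now on we assume that $\overline{X}\cong\PP^{p-1}$. For a model $Y$, let $\Lambda(Y)\subset\Cl^\Gamma(Y)$ be the subgroup formed by the classes of invariant divisors.

\begin{proposition}
\label{proposition:class-group}
Let $Y$ be a model that is a klt Fano variety with $\mathrm{rk}\,\Cl^\Gamma(Y)=1$. Then
$$
\Lambda(Y)=\ZZ K_Y\quad\text{and}\quad\Cl^\Gamma(Y)/\ZZ K_Y\cong\ZZ/p\ZZ.
$$
If $\overline{Y}$ is locally factorial, then $\overline{Y}\cong\PP^{p-1}$.
\end{proposition}

\begin{proof}
Let $D$ be an invariant divisor. Then $D\sim_{\QQ}tK_Y$ for some $t\in\QQ$. After adding a multiple of $K_Y$ to $D$, we have $0\leqslant t<1$. Then $D-K_Y$ is ample, and $|D|\ne\varnothing$ by Lemma~\ref{lemma:non-vanishing}. Since $-K_Y$ is ample, this forces $t=0$ and $D\sim 0$. So $\Lambda(Y)=\ZZ K_Y$.

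The quotient $\Cl^\Gamma(Y)/\Lambda(Y)$ is a version of the Amitsur group, cf. \cite{BCDP}, and it does not depend on the model. Indeed, $\mathrm{Div}(\overline{Y})$ is a permutation module, so its first cohomology group vanishes. The exact sequence
$$
0\longrightarrow\kbar(Y)^*/\kbar^*\longrightarrow\mathrm{Div}(\overline{Y})\longrightarrow\Cl(\overline{Y})\longrightarrow 0
$$
then identifies this quotient with $H^1(\Gamma,\kbar(Y)^*/\kbar^*)$. The first part of the proof applies to $X$ itself, and we obtain
$$
\Cl^\Gamma(Y)/\ZZ K_Y\cong\Cl^\Gamma(X)/\ZZ K_X\cong\ZZ/p\ZZ.
$$

Suppose that $\overline{Y}$ is locally factorial. The Picard group of a klt Fano variety has no torsion \cite[Proposition~2.1.2]{IP}. Hence $\Cl^\Gamma(Y)\cong\ZZ$, and $-K_Y\sim pA$ for an ample Cartier divisor $A$ on $\overline{Y}$. Since $p=\dim Y+1$, the Kobayashi--Ochiai theorem \cite[Theorem~3.1.14]{IP} gives $\overline{Y}\cong\PP^{p-1}$.
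\end{proof}

We now construct models. By a \emph{valuation} we mean the order of vanishing along a prime divisor over $\overline{X}$. We write $A_Y(w)$ for the log discrepancy of a valuation $w$ with respect to $Y$. If $D$ is a $\QQ$-Cartier divisor on $Y$, then $w(D)$ is the coefficient of $w$ in its pullback. For a form $h$ on $\overline{X}$, we put $w(h)=w(\{h=0\})$.

\begin{remark}
\label{remark:codimension}
Suppose that $Y$ is smooth and the centre of $w$ on $Y$ has codimension $c$. Then $A_Y(w)\geqslant c$, with equality only if $w$ is the multiplicity along this centre. Indeed, blow up the generic point of the centre. The exceptional divisor has log discrepancy $c$. If it is not $w$, then the new centre of $w$ lies in it and has codimension at least two, so $A_Y(w)\geqslant 2+(c-1)$.
\end{remark}

\begin{proposition}
\label{proposition:model}
Let $F\in|-K_X|$ be an invariant divisor. Let $\mathcal{V}$ be an orbit of valuations that are exceptional over $X$ and satisfy $A_X(v)=v(F)$. Then there is a model $Y$ with the following properties.
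\begin{enumerate}[\normalfont(1)]
\item The prime divisors on $Y$ are the elements of $\mathcal{V}$ and the prime divisors on $X$ that are not contained in $F$.
\item $Y$ is a klt Fano variety, $\mathrm{rk}\,\Cl^\Gamma(Y)=1$, and $-K_Y\sim E$, where $E$ is the sum of the divisors in $\mathcal{V}$.
\item For every valuation $w$, one has
\begin{equation}
\label{equation:log-discrepancy}
A_Y(w)=A_X(w)-w(F)+w(E),\qquad w(E)=\max_{(c,\varphi)}\frac{-w(\varphi)}{c}.
\end{equation}
Here $c$ runs over positive integers, and $\varphi$ runs over non-zero regular functions on $\overline{X}\setminus F$ such that $v(\varphi)\geqslant -c$ for all $v\in\mathcal{V}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\Lambda(X)=\ZZ K_X$, the divisor $F$ is reduced and its components form one orbit. The pair $(X,F)$ is log canonical by Lemma~\ref{lemma:alpha}. So, for a small rational $\epsilon>0$, the pair $(X,(1-\epsilon)F)$ is klt, and each $v\in\mathcal{V}$ has log discrepancy $\epsilon A_X(v)<1$ with respect to it. By the equivariant form of \cite[Corollary~1.4.3]{BCHM}, there is a birational $G$-morphism $\pi\colon Z\to X$ whose exceptional divisors are exactly the elements of $\mathcal{V}$, and such that all invariant divisors on $Z$ are $\QQ$-Cartier. Let $E_Z$ be the sum of the exceptional divisors, and let $F_Z$ be the proper transform of $F$. Then $\mathrm{rk}\,\Cl^\Gamma(Z)=2$ and $K_Z+F_Z+E_Z\sim 0$. Moreover, $Z$ is of Fano type, since
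$$
K_Z+(1-\epsilon)F_Z+\big(1-\epsilon A_X(v)\big)E_Z=\pi^*\big(K_X+(1-\epsilon)F\big)\sim_{\QQ}\epsilon\pi^*K_X.
$$

Run the equivariant Minimal Model Program for the effective divisor $F_Z$. It ends with a klt model $Y$ of Fano type on which the pushforward $F_Y$ of $F_Z$ is semiample. It contracts either all components of $F_Z$ and no other divisor, or no divisor at all. Let $E$ be the pushforward of $E_Z$.

Suppose that no divisor is contracted. Then $F_Y\ne 0$, so a multiple of $F_Y$ defines a contraction onto a variety of positive dimension. Its general fibre is of Fano type, hence rationally connected. By Proposition~\ref{proposition:solid}, the contraction is birational, so $F_Y$ is nef and big. Lemma~\ref{lemma:non-vanishing} now says that $|K_Y+F_Y|\ne\varnothing$. This is impossible, because $K_Y+F_Y\sim -E$. Thus $F_Z$ is contracted, which proves (1) and (2).

Let $\omega$ be a rational volume form whose divisor on $X$ is $-F$. Its divisor on $Y$ is $-E$. Hence $A_X(w)-w(F)$ and $A_Y(w)-w(E)$ are both equal to $1+w(\omega)$, which is the first formula in \eqref{equation:log-discrepancy}. By (1), the functions $\varphi$ in the statement are the non-zero sections of $\OO_{\overline{Y}}(cE)$. For each of them $w(\varphi)+cw(E)\geqslant 0$. Equality holds for a general section when $cE$ is very ample. This gives the second formula.
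\end{proof}

\section{Equivariant geometry of projective space: secant varieties}
\label{section:secant}

In this section we work over $\kbar$. We begin with an elliptic normal curve $C\subset\PP^{q-1}$ of any odd degree $q=2g+1\geqslant 3$. Put $L=\OO_C(1)$, so that the points of $\PP^{q-1}$ are the non-zero linear functionals on $H^0(L)$ up to scaling. The span $\langle D\rangle$ of an effective divisor $D$ on $C$ consists of the functionals that vanish on $H^0(L(-D))$. By the Riemann--Roch theorem, $\dim\langle D\rangle=\deg D-1$ whenever $\deg D\leqslant 2g$. Therefore
\begin{equation}
\label{equation:spans}
\langle D\rangle\cap\langle D'\rangle=\big\langle\min(D,D')\big\rangle\quad\text{if $\deg D\leqslant g$ and $\deg D'\leqslant g$.}
\end{equation}

For $1\leqslant i\leqslant g$, the secant variety $S_i$ is the union of the spans of all effective divisors of degree $i$. We set $S_0=\varnothing$. By \eqref{equation:spans}, the variety $S_i$ is birational to a projectivized vector bundle of rank $i$ over $\mathrm{Sym}^iC$. So it has codimension $q-2i$, and it is birational to $C\times\PP^{2i-2}$. It is classical that the hypersurface $S_g$ has degree $q$, see \cite{BH,Fisher}.

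Let $v_i$ be the valuation given by the multiplicity along $S_i$. Its log discrepancy is $q-2i$, and the corresponding prime divisor is birational to $C\times\PP^{q-3}$.

\begin{lemma}
\label{lemma:multiplicities}
Let $h$ be a non-zero form of degree $d$ on $\PP^{q-1}$, and put $\mu_i=v_i(h)$. Then, for $1\leqslant j<i\leqslant g$, one has
$$
\frac{d-\mu_i}{i}\leqslant\frac{d-\mu_j}{j}\qquad\text{and}\qquad\frac{\mu_i}{q-2i}\leqslant\frac{\mu_j}{q-2j}.
$$
\end{lemma}

\begin{proof}
Some partial derivative $h'$ of $h$ of order $\mu_i$ does not vanish identically on $S_i$. It has degree $d-\mu_i$, and it has multiplicity at least $\mu_j-\mu_i$ along $S_j$. Restrict $h'$ to the span of $i$ general points of $C$, and take these points as the coordinate points. The span of any $j$ of them lies in $S_j$. Hence each monomial of the restriction has degree at most $d-\mu_j$ in any $j$ of the $i$ variables. Averaging over all choices of $j$ variables, we get $\frac{j}{i}(d-\mu_i)\leqslant d-\mu_j$. This is the first inequality.

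Since $\deg S_g=q$, we have $\mu_g\leqslant\frac{d}{q}$. The first inequality then gives $\frac{d-\mu_l}{l}\geqslant\frac{d-\mu_g}{g}\geqslant\frac{2d}{q}$, that is,
\begin{equation}
\label{equation:degree-bound}
\frac{\mu_l}{q-2l}\leqslant\frac{d}{q}\quad\text{for all $1\leqslant l\leqslant g$.}
\end{equation}

Now take a general point $x\in S_j$, and let $D$ be the divisor of degree $j$ with $x\in\langle D\rangle$. By Terracini's lemma, the embedded tangent space to $S_j$ at $x$ is $\langle 2D\rangle$. The projection $\rho$ from this space maps $C$ to an elliptic normal curve $C'$ of odd degree $q-2j\geqslant 3$. Expand $h$ in affine coordinates centred at $x$, and let $h_0$ be its lowest homogeneous part. It has degree $\mu_j$. Near $x$, the function $h$ lies in the $\mu_j$-th power of the ideal of $S_j$, so $h_0$ comes from a form on the target of $\rho$.

If $y$ is a general point of $S_{i-j}$, then the line through $x$ and $y$ lies in $S_i$. Thus $h$ belongs to the $\mu_i$-th power of the ideal of this line. That ideal is homogeneous in our affine coordinates, so the same holds for $h_0$. Hence $h_0$ has multiplicity at least $\mu_i$ at $\rho(y)$, which is a general point of the secant variety $S_{i-j}$ of $C'$. The second inequality is now \eqref{equation:degree-bound} for the curve $C'$, the form $h_0$ and $l=i-j$.
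\end{proof}

For the rest of the section, let $q=p\geqslant 5$, let $X$ be as in Section~\ref{section:Fano}, and let $C\subset\overline{X}$ be invariant. Then all $S_i$ and all $v_i$ are invariant. Write
$$
F=S_g=\{f=0\}\in|-K_X|.
$$
By Lemma~\ref{lemma:alpha}, every valuation $w$ satisfies
\begin{equation}
\label{equation:lc}
w(f)\leqslant A_X(w).
\end{equation}

By \cite{Atiyah}, there is a stable vector bundle $\mathcal{E}$ of rank two on $C$ with $\det\mathcal{E}=L$. If $D$ is a divisor of degree $i\leqslant g$, then $\mathcal{E}(-D)$ is stable of positive degree, so $h^0(\mathcal{E}(-D))=p-2i$. In particular, $h^0(\mathcal{E})=p$. Each $x\in H^0(L)^*$ defines a skew-symmetric form
$$
\Phi_x(s,t)=x(s\wedge t)
$$
on $H^0(\mathcal{E})$. The next lemma is essentially known \cite{Polishchuk,Fisher}; we include a short proof.

\begin{lemma}
\label{lemma:kernel}
Let $x$ be a point of $\overline{X}$.
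\begin{enumerate}[\normalfont(1)]
\item If $x\in\langle D\rangle\setminus S_{i-1}$, where $1\leqslant\deg D=i\leqslant g$, then $\ker\Phi_x=H^0(\mathcal{E}(-D))$. In particular, $\Phi_x$ has rank $2i$.
\item If $x\notin F$, then $\ker\Phi_x$ is one-dimensional, and it determines the point $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be a non-zero section of $\mathcal{E}$, and let $B$ be its divisor of zeros. Then $\deg B\leqslant g$ by stability, and we have an exact sequence
$$
0\longrightarrow\OO_C(B)\longrightarrow\mathcal{E}\xrightarrow{\ s\wedge\ }L(-B)\longrightarrow 0.
$$
If $B\ne 0$, then $H^1(\OO_C(B))=0$ and $s\wedge H^0(\mathcal{E})=H^0(L(-B))$. In this case $s\in\ker\Phi_x$ if and only if $x\in\langle B\rangle$.

If $B=0$, then $s\wedge H^0(\mathcal{E})$ is the kernel of the non-zero extension class $e_s\in H^1(L^{-1})=H^0(L)^*$. In this case $s\in\ker\Phi_x$ if and only if $x=[e_s]$. Moreover, $[e_s]\notin F$. Otherwise $e_s$ would vanish on $H^0(L(-D'))$ for an effective divisor $D'$ of degree $g$, so the inclusion $L(-D')\subset L$ would lift to $\mathcal{E}$. Since $\deg L(-D')=g+1$, this would contradict stability.

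Now (1) follows from \eqref{equation:spans}, which shows that $x\in\langle B\rangle$ if and only if $B\geqslant D$. Suppose that $x\notin F$. Then $\ker\Phi_x\ne 0$ because $p$ is odd. Every non-zero $s\in\ker\Phi_x$ vanishes nowhere, and $x=[e_s]$. If the kernel contained two independent sections $s$ and $t$, then some non-trivial combination of them would vanish at a zero of $s\wedge t$. This proves~(2).
\end{proof}

Let $P(x)=\Phi_x^{\wedge g}$, considered as an element of $\bigwedge^{p-1}H^0(\mathcal{E})^*\cong H^0(\mathcal{E})$. Its coordinates $P_1,\ldots,P_p$ are forms of degree $g$, which are the submaximal Pfaffians of $\Phi_x$ up to constants. The vector $P(x)$ lies in $\ker\Phi_x$, and it is non-zero exactly when $\Phi_x$ has rank $2g$. Let $X'\cong\PP^{p-1}$ be the space of lines in $H^0(\mathcal{E})$, and let
$$
\psi\colon\overline{X}\dashrightarrow X'
$$
be the map given by $P$. By Lemma~\ref{lemma:kernel}(2), it is an injective morphism on $\overline{X}\setminus F$. Hence $\psi$ is birational, and it is an open embedding on $\overline{X}\setminus F$ by Zariski's main theorem. So the Jacobian determinant of $P_1,\ldots,P_p$ has no zeros outside $F$. Its degree is $p(g-1)$, so it is a non-zero constant multiple of $f^{g-1}$.

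For a valuation $w$, put $w(P)=\min_a w(P_a)$. If the minimum is attained at $a$, then the centre of $w$ on $X'$ meets the $a$-th standard affine chart. The pullback of the standard volume form of this chart has divisor $(g-1)F-p\{P_a=0\}$ on $X$. Therefore
\begin{equation}
\label{equation:Jacobian}
A_{X'}(w)=A_X(w)+(g-1)w(f)-p\,w(P).
\end{equation}

\begin{lemma}
\label{lemma:two-centres}
Suppose that the centre of a valuation $w$ on $X$ lies in $S_i$ but not in $S_{i-1}$, where $1\leqslant i\leqslant g$. Then $A_{X'}(w)\geqslant i$ and $A_X(w)\geqslant p-2i$. The last inequality is strict unless $w=v_i$.
\end{lemma}

\begin{proof}
The assertions about $A_X(w)$ follow from Remark~\ref{remark:codimension}. The closure of the graph of $\psi$ consists of pairs $(x,[s])$ with $s\in\ker\Phi_x$. The centre of $w$ on this closure maps onto its centres on $X$ and on $X'$. By Lemma~\ref{lemma:kernel}(1), the centre on $X'$ thus lies in the closure of the union of the subspaces $\PP(H^0(\mathcal{E}(-D)))$, where $D\in\mathrm{Sym}^iC$. This union has dimension at most $i+(p-2i-1)$, so its codimension in $X'$ is at least $i$. Remark~\ref{remark:codimension} gives $A_{X'}(w)\geqslant i$.
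\end{proof}

Here is the main result of this section.

\begin{proposition}
\label{proposition:key}
One has $v_i(f)=p-2i$ and $v_i(P)=g-i$ for all $1\leqslant i\leqslant g$. If a valuation $w$ is exceptional over $X$ and differs from $v_1,\ldots,v_g$, then
$$
A_X(w)-2w(P)\geqslant 2.
$$
\end{proposition}

\begin{proof}
For $x\in S_i$, the form $\Phi_x$ has rank at most $2i$, so $\Phi_x^{\wedge(i+1)}=0$. Expanding $(\Phi_x+\Phi_y)^{\wedge g}$ in $y$, we see that $v_i(P)\geqslant g-i$. Combining this with Lemma~\ref{lemma:two-centres}, \eqref{equation:lc} and \eqref{equation:Jacobian}, we obtain
$$
i\leqslant A_{X'}(v_i)=(p-2i)+(g-1)v_i(f)-p\,v_i(P)\leqslant g(p-2i)-p(g-i)=i.
$$
Since $g\geqslant 2$, this forces $v_i(f)=p-2i$ and $v_i(P)=g-i$.

Let $w$ be as in the statement. If its centre is not contained in $F$, then $w(P)=0$ and $A_X(w)\geqslant 2$. Otherwise, choose $i$ as in Lemma~\ref{lemma:two-centres}. Since $2(g-1)=p-3$, formula \eqref{equation:Jacobian} gives
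$$
p\big(A_X(w)-2w(P)\big)=(p-3)\big(A_X(w)-w(f)\big)+A_X(w)+2A_{X'}(w).
$$
By \eqref{equation:lc} and Lemma~\ref{lemma:two-centres}, the right-hand side is strictly greater than $(p-2i)+2i=p$. So the integer $A_X(w)-2w(P)$ is at least $2$.
\end{proof}

\section{The proof of Main Theorem}
\label{section:proof}

Let $X$ be either $\PP^{p-1}$ with an action of a finite group $G\supset\HH_p$, or a non-trivial Severi--Brauer variety of degree $p$. In both cases \eqref{equation:assumption} holds, and $X$ is solid by Proposition~\ref{proposition:solid}. Assertions (i) and (ii) of Main Theorem and of Theorem~\ref{theorem:SB} follow from Lemma~\ref{lemma:alpha} and Proposition~\ref{proposition:class-group}. Note here that $\Lambda(Y)=\Cl(Y)$ in case (b).

We turn to assertion (iii) of both theorems. Let $p=2g+1\geqslant 7$, let $C$ be an invariant elliptic normal curve, and fix $j$ with $2\leqslant j\leqslant g-1$. We use the notation of Section~\ref{section:secant}. By Proposition~\ref{proposition:key}, we have $A_X(v_j)=v_j(F)$. Let $Y$ be the model that Proposition~\ref{proposition:model} associates with $F$ and $\mathcal{V}=\{v_j\}$, and let $E\subset Y$ be the divisor $v_j$.

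\begin{theorem}
\label{theorem:discrepancies}
For every $1\leqslant i\leqslant g$, one has
\begin{equation}
\label{equation:values}
A_Y(v_i)=v_i(E)=\max\Big\{\frac{i}{j},\frac{p-2i}{p-2j}\Big\}.
\end{equation}
Every other valuation $w$ that is exceptional over $Y$ satisfies $A_Y(w)\geqslant 2$. In particular, $Y$ has terminal singularities.
\end{theorem}

\begin{proof}
Let $w$ be any valuation. Choose a linear form $\ell$ with $w(\ell)=0$, and an index $a$ with $w(P_a)=w(P)$. By Proposition~\ref{proposition:key},
$$
v_j\Big(\frac{\ell^p}{f}\Big)\geqslant-(p-2j),\qquad v_j\Big(\frac{P_a^p}{f^g}\Big)\geqslant p(g-j)-g(p-2j)=-j.
$$
Substituting these two functions into \eqref{equation:log-discrepancy}, we get
\begin{equation}
\label{equation:two-bounds}
(p-2j)\,w(E)\geqslant w(f),\qquad j\,w(E)\geqslant g\,w(f)-p\,w(P).
\end{equation}
Add twice the second inequality to the first one and divide by $p$. The result is $w(E)\geqslant w(f)-2w(P)$, so that
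$$
A_Y(w)=A_X(w)-w(f)+w(E)\geqslant A_X(w)-2w(P).
$$
If $w$ is exceptional over $Y$ and $w\notin\{v_1,\ldots,v_g\}$, then $w$ is exceptional over $X$, because $v_g$ is the only divisor contracted by $X\dashrightarrow Y$. Hence $A_Y(w)\geqslant 2$ by Proposition~\ref{proposition:key}.

Now let $w=v_i$. Then $A_Y(v_i)=v_i(E)$, since $A_X(v_i)=v_i(f)$. The inequalities \eqref{equation:two-bounds} say that $v_i(E)$ is at least the maximum in \eqref{equation:values}. For the opposite inequality, take a pair $(c,\varphi)$ as in \eqref{equation:log-discrepancy}. Write $\varphi=h/f^m$ for a form $h$ of degree $d=pm$, and put $\mu_l=v_l(h)$ and $c_l=-v_l(\varphi)=m(p-2l)-\mu_l$. Then $c_j\leqslant c$ and
$$
\frac{c_l}{l}=\frac{d-\mu_l}{l}-2m,\qquad\frac{c_l}{p-2l}=m-\frac{\mu_l}{p-2l}.
$$
By Lemma~\ref{lemma:multiplicities}, the first ratio does not increase with $l$, and the second does not decrease. Thus $c_i\leqslant\frac{i}{j}c$ for $i\geqslant j$, and $c_i\leqslant\frac{p-2i}{p-2j}c$ for $i\leqslant j$. This proves \eqref{equation:values}. Finally, the maximum in \eqref{equation:values} is greater than $1$ for $i\ne j$, so $Y$ is terminal.
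\end{proof}

Thus $Y$ is a $G$-Mori fibre space over a point. Let us identify $\overline{Y}$ with $Y_{C,j}$. Since $v_g(E)=\frac{g}{j}$, every section of $\OO_{\overline{Y}}(jrE)$ has a pole of order at most $gr$ along $F$. So these sections are the functions $h/f^{gr}$, where $\deg h=pgr$ and
$$
v_j(h)\geqslant gr(p-2j)-jr=pr(g-j).
$$
This is the linear system of Example~\ref{example:models} with $N=pr$, and it embeds $\overline{Y}$ when $r$ is sufficiently divisible.

By Proposition~\ref{proposition:model}(1), the group $\Cl(\overline{Y})$ is generated by $E$ and the transform $H$ of a general hyperplane, subject to the single relation $pH\sim(p-2j)E$. Since $p$ and $p-2j$ are coprime, $\Cl(\overline{Y})\cong\ZZ$.

It remains to recover $j$ and $C$ from $\overline{Y}$. By Theorem~\ref{theorem:discrepancies}, the smallest log discrepancy of an exceptional divisor over $\overline{Y}$ is
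$$
\min\big\{A_Y(v_{j+1}),A_Y(v_{j-1})\big\}=1+\frac{1}{M},\quad\text{where}\quad M=\max\Big\{j,\frac{p}{2}-j\Big\}\geqslant 2.
$$
If $M$ is an integer, then $j=M$. Otherwise $j=\frac{p}{2}-M$. The minimum is attained by exactly one divisor, which is $v_{j+1}$ or $v_{j-1}$. This divisor is birational to $C\times\PP^{p-3}$, so $C$ is the Albanese variety of any of its smooth models. This finishes the proof of Main Theorem and of Theorem~\ref{theorem:SB}(iii).

\begin{proof}[Proof of Corollaries~\ref{corollary:uncountable} and \ref{corollary:primitive}]
Let $C$ be a complex elliptic curve with origin $o$, embedded by $|p\cdot o|$. The group $G_C=C[p]\rtimes\mathrm{Aut}(C,o)$ preserves this linear system, so it embeds into $\mathrm{PGL}_p(\CC)$. In suitable coordinates, its subgroup $C[p]$ is $\HH_p$. Letting $C$ vary, we obtain Corollary~\ref{corollary:uncountable} from Main Theorem. We also see that $\PP^{p-1}$ is $G_C$-solid and is not $G_C$-birationally rigid.

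Suppose that $G_C$ is not primitive. Since $p$ is prime and $\HH_p$ acts irreducibly, $G_C$ has an orbit of length $p$ in $\PP^{p-1}$. The kernel of the action of $\HH_p$ on this orbit has order $p$ and is normal in $G_C$. Thus $\mathrm{Aut}(C,o)$ has an eigenvector in $C[p]\cong\mathbb{F}_p^2$. This cannot happen if $p\equiv 3\bmod 4$ and $\mathrm{Aut}(C,o)\cong\mumu_4$, or if $p\equiv 2\bmod 3$ and $\mathrm{Aut}(C,o)\cong\mumu_6$, because then $t^2+1$ or $t^2+t+1$, respectively, is irreducible over $\mathbb{F}_p$. This proves Corollary~\ref{corollary:primitive}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:SB}\textup{(iv)}]
If $p\leqslant 3$, then terminal varieties of dimension $p-1$ are smooth, so $\mathcal{P}(X)$ consists of Severi--Brauer varieties. By \cite{Amitsur}, their Brauer classes are multiples of the class of $X$. Hence $\mathcal{P}(X)$ is finite.

Suppose that $p\geqslant 5$, and let $\mathcal{A}$ be the division algebra that corresponds to $X$. The reduced characteristic polynomial of the generic element of $\mathcal{A}$ has geometric Galois group $\mathfrak{S}_p$. Since $\Bbbk$ is Hilbertian, infinitely many different $\mathfrak{S}_p$-extensions $\mathbb{L}/\Bbbk$ occur as splitting fields of reduced characteristic polynomials of elements of $\mathcal{A}$, see \cite[\S3.3]{Serre}. It suffices to construct, for each of them, a member of $\mathcal{P}(X)$ that determines $\mathbb{L}$.

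Choose coordinates $x_1,\ldots,x_p$ on $\overline{X}$ that diagonalize the given element of $\mathcal{A}$. Then $\Gamma$ permutes the coordinate hyperplanes through $\mathrm{Gal}(\mathbb{L}/\Bbbk)=\mathfrak{S}_p$. Put $f=x_1\cdots x_p$ and $F=\{f=0\}$. For a non-empty proper subset $I\subset\{1,\ldots,p\}$, let $v_I$ be the multiplicity along the subspace $\{x_a=0\ \text{for}\ a\in I\}$. Then $A_X(v_I)=v_I(F)=|I|$. Let $Y$ and $E$ be given by Proposition~\ref{proposition:model} for the orbit $\mathcal{V}=\{v_I:|I|=2\}$.

Let $w$ be a valuation, and put $m=\max_a w(x_a)$. Note that $\min_a w(x_a)=0$. Substituting the functions $x_a^p/f$ and $f/x_a^p$ into \eqref{equation:log-discrepancy}, we get
\begin{equation}
\label{equation:toric-bounds}
2w(E)\geqslant w(f),\qquad(p-2)w(E)\geqslant pm-w(f).
\end{equation}
Hence $w(E)\geqslant m$ and
$$
A_Y(w)\geqslant\big(A_X(w)-w(f)\big)+m,
$$
where both summands are non-negative integers.

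Suppose that $w$ is exceptional over $Y$ and $A_Y(w)<2$. If $m=0$, then $A_X(w)=1$, so $w$ is a divisor on $X$ that is not contained in $F$. Such a divisor is not exceptional over $Y$. Therefore $m=1$ and $A_X(w)=w(f)=|I|$, where $I=\{a:w(x_a)=1\}$. By Remark~\ref{remark:codimension}, we have $w=v_I$, and $|I|\ne 2$ since $w\notin\mathcal{V}$. Then \eqref{equation:toric-bounds} gives
$$
A_Y(w)\geqslant\max\Big\{\frac{|I|}{2},\frac{p-|I|}{p-2}\Big\}>1.
$$
So $Y$ is terminal, and $Y\in\mathcal{P}(X)$.

Next, take a pair $(c,\varphi)$ as in \eqref{equation:log-discrepancy}. Every Laurent monomial $x_1^{u_1}\cdots x_p^{u_p}$ that occurs in $\varphi$ satisfies $\sum u_a=0$ and $u_a+u_b\geqslant-c$ for all $a\ne b$. Summing over $b\ne a$, we get $(p-2)u_a\geqslant-(p-1)c$. Hence
$$
A_Y\big(v_{\{a\}}\big)\leqslant\frac{p-1}{p-2}<2.
$$
Thus the exceptional divisors over $\overline{Y}$ of log discrepancy less than $2$ are all of the form $v_I$, and they include $v_{\{1\}},\ldots,v_{\{p\}}$. The kernel of the action of $\Gamma$ on this set is $\mathrm{Gal}(\kbar/\mathbb{L})$. So the variety $Y$ determines the field $\mathbb{L}$, as required.
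\end{proof}

\end{document}
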